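\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Generic regularity of the branching set\\ in two-phase Bernoulli problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-phase Bernoulli problem in its classical form, where the phases are disjoint, and in its one-sided form, where they are nested. We prove that, in every dimension $N$ and for generic boundary data, the flat branching points form a $C^{1,\eps}$ manifold of dimension $N-2$, along which the two free boundaries detach exactly at the rate $3/2$. In the classical problem, and in the one-sided problem below the critical dimension, this manifold is the whole branching set. The proof combines a weighted estimate for differences of solutions, which is uniform with respect to the contact set, with a Runge approximation theorem that requires no information on the singular points of the free boundary.
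\end{abstract}

\noindent{\footnotesize\textbf{AMS-Subject Classification} 35R35.}

\tableofcontents

\section{Introduction}

\subsection{Branching of Bernoulli free boundaries - an overview}
The free boundary of a minimizer of the one-phase Bernoulli problem of Alt and Caffarelli \cite{AC} is smooth outside a closed set of dimension at most $N-N^\ast$. Here $N^\ast$ is the lowest dimension in which a singular minimizing cone exists. One has $N^\ast\ge5$ by \cite{JS}, and $N^\ast=7$ by the recent preprint \cite{OAI}.

With two phases a different kind of singularity appears, already in the plane. The two free boundaries may coincide in one region and be distinct in another, and the transition occurs at the \emph{branching points}. For the problem of Alt, Caffarelli and Friedman \cite{ACF}, De Philippis, Spolaor and Velichkov \cite{DSV} proved that both boundaries are $C^{1,\alpha}$ near such points. Ferreri and Velichkov \cite{FV} introduced the one-sided version of the problem and proved $C^{1,1/2}$ regularity at its flat points. Examples of branching are constructed in \cite{DEST,DSV2}.

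These theorems describe each boundary, but not the set along which the two separate. In the plane this set is locally finite, by the work of Ferreri, Spolaor and Velichkov \cite{FSV1,FSV3}. In higher dimension there is a dimension bound for the related problem of a single phase touching an analytic wall \cite{FSV2}. The linearization at a branching point is the thin obstacle problem, whose free boundary contains degenerate points of arbitrarily high order and need not be a manifold. Thus one can hope for a complete description only for generic data.

Generic regularity is usually proved by moving the solution in a monotone one-parameter family, and comparing the size of the singular set with the speed at which it is swept away. This works in low dimension. For the obstacle problem it gives the result in $\R^4$ \cite{FRS} and in $\R^5$ \cite{Kim}, and for the thin obstacle problem up to $\R^4$ \cite{FRRO,FRTL}; see \cite{FRY} for the one-phase Bernoulli problem. In the two-phase problems there is a further difficulty: a monotone change of the data pushes both free boundaries in the same direction, so the gap between them does not vary monotonically. We are not aware of a previous generic result for their branching sets.

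\subsection{Statement of the problem}
Let $D$ be the unit ball of $\R^N$, $N\ge2$, and let $\Lambda_u,\Lambda_v>0$. We write $\Omega_u=\{u>0\}\cap D$, $\Omega_v=\{v>0\}\cap D$ and minimize
\[
\mathcal F(u,v)=\int_D\big(|\nabla u|^2+|\nabla v|^2\big)+\Lambda_u|\Omega_u|+\Lambda_v|\Omega_v|
\]
among the pairs $u,v\in H^1(D)$ with given boundary values. We treat two constraints at once and label them by a sign $\sigma$.
\begin{itemize}
\item \emph{The one-sided problem} ($\sigma=1$). Here $\Lambda_u>\Lambda_v$ and the constraint is $u\ge v\ge0$. The space of data is $\mathcal G=\{(u_0,v_0)\in C^\infty(\partial D)^2: u_0>v_0>0\}$.
\item \emph{The classical problem} ($\sigma=-1$). The constraint is $u,v\ge0$, $uv=0$. The data are the pairs $(f^+,f^-)$ with $f\in\mathcal G=C^\infty(\partial D)$.
\end{itemize}
In both cases $\mathcal G$ carries the $C^\infty$ topology and is a Baire space.

\subsection{Notations and main results}
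Let $Reg(u,v)$ be the set of points of $\partial\Omega_u\cap\partial\Omega_v\cap D$ at which a blow-up of $(u,v)$ is a pair of half-plane solutions. It contains all the two-phase points if $\sigma=-1$ \cite{DSV}. If $\sigma=1$ it contains all of them except a closed set of dimension at most $N-N^\ast$, which is empty for $N<N^\ast$ \cite{FV}. On $Reg(u,v)$ we have
\begin{equation}\label{e:twophase}
|\nabla v|^2-\Lambda_v=\sigma\big(\Lambda_u-|\nabla u|^2\big)\ge0 ,
\end{equation}
while $|\nabla u|^2=\Lambda_u$ and $|\nabla v|^2=\Lambda_v$ on the respective regular one-phase boundaries.

\begin{definition}
The set of \emph{threshold points} of a minimizer is
\[
\mathcal B(u,v)=\{x\in Reg(u,v):|\nabla v(x)|^2=\Lambda_v\}.
\]
A threshold point $x_0$ is \emph{degenerate} if $\dist(x,\partial\Omega_v)=o(|x-x_0|^{3/2})$ as $x\to x_0$ in $\partial\Omega_u$.
\end{definition}

Since the gradients are continuous, every branching point in $Reg(u,v)$ is a threshold point. For special minimizers the degenerate set can be large: for a pair of half-plane solutions with slopes $\sqrt{\Lambda_u}$ and $\sqrt{\Lambda_v}$ it is the whole interface. Our main result is the following.

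\begin{theorem}\label{t:main}
Let $N\ge2$ and $\sigma=\pm1$. For all data in a residual subset of $\mathcal G$, the minimizer $(u,v)$ is unique and has no degenerate threshold points. Moreover:
\begin{enumerate}
\item[(A)] $\mathcal B(u,v)$ is a (possibly empty) $(N-2)$-dimensional manifold of class $C^{1,\eps}$, $\eps=\eps(N)>0$.
\item[(B)] Near each of its points, $\mathcal B(u,v)$ divides $\partial\Omega_u$ into two parts. On one of them the free boundaries coincide and $|\nabla v|^2>\Lambda_v$. On the other one
\[
C^{-1}\dist\big(x,\mathcal B(u,v)\big)^{3/2}\le\dist(x,\partial\Omega_v)\le C\dist\big(x,\mathcal B(u,v)\big)^{3/2}.
\]
\end{enumerate}
\end{theorem}

We deduce it from a statement in the sense of measure. Let $\mathcal P=(-1,1)^{\N}$, with the product of the uniform probability measures.

\begin{theorem}\label{t:ae}
For every $g\in\mathcal G$ there are smooth perturbations $\phi_k$ such that $p\mapsto g_p=g+\sum_kp_k\phi_k$ is continuous from $\mathcal P$ to $\mathcal G$, and the conclusions of Theorem \ref{t:main} hold for the datum $g_p$ for almost every $p\in\mathcal P$.
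\end{theorem}

\begin{corollary}\label{c:open}
Let $\sigma=1$ and $N<N^\ast$. For an open and dense set of data, the branching set of every minimizer is a compact manifold satisfying (A) and (B). In particular, in $\R^3$ it is a finite union of disjoint closed $C^{1,\eps}$ curves.
\end{corollary}

The proof is a count of parameters, in the spirit of the Sard--Smale theorem. A point of the interface has $N-1$ coordinates, and we show that being degenerate at a given point imposes $N$ independent conditions on the data. Section \ref{s:class} classifies the threshold points. Section \ref{s:diff} shows that the difference of two solutions, both degenerate at the origin, decays at a definite rate, whereas the linearized problem always has $N$ independent solutions that decay more slowly. Section \ref{s:data} shows that the latter can be produced by changing the boundary data. The count is done in Section \ref{s:proofs}.

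The conical singularities that exist for $N\ge N^\ast$ are not removed by our theorems. The argument of Section \ref{s:data} works in their presence.

\section{Preliminaries}\label{s:prelim}
We collect the basic properties of minimizers, pass to hodograph variables near a threshold point, and list the results on the thin obstacle problem that we need.

\subsection{Minimizers}
We write a pair as $U=(u_1,u_2)=(u,\sigma v)$ and its trace as $g=(g_1,g_2)$. We set $(\Lambda_1,\Lambda_2)=(\Lambda_u,\Lambda_v)$ and $(\Omega_1,\Omega_2)=(\Omega_u,\Omega_v)$. With this choice of sign, in both problems the admissible pairs form a lattice for the componentwise order, and
\begin{equation}\label{e:modular}
\mathcal F(U\vee U')+\mathcal F(U\wedge U')=\mathcal F(U)+\mathcal F(U').
\end{equation}
Consequently,
\begin{equation}\label{e:lattice}
\parbox{0.85\textwidth}{if $U,U'$ are minimizers with data $g\le g'$, then $U\wedge U'$ and $U\vee U'$ are minimizers with data $g$ and $g'$ respectively.}
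\end{equation}

The following facts are standard. Comparison with harmonic replacements shows that minimizers are H\"older continuous in $\overline D$, with a bound depending on the Lipschitz norm of the datum. If the data converge, a subsequence of the minimizers converges uniformly to a minimizer. By non-degeneracy, limits of free boundary points are free boundary points.

If $\sigma=1$ and $\Omega_v\subset\Omega_u$, the pair $(u\vee v,u\wedge v)$ has the same energy as $(u,v)$. Hence minimizers of the one-sided problem also minimize under the weaker constraint $\Omega_v\subset\Omega_u$. Thus, in both problems, $u_i$ is harmonic in $\Omega_i$. By the maximum principle, every component of $\Omega_i$ reaches a point of $\partial D$ at which $g_i\ne0$. For the same reason, if $\sigma=1$ then $u>v$ wherever $u>0$.

\subsection{Hodograph charts}
Throughout the paper $\alpha=1/3$. We use the $\eps$-regularity theorems of \cite{FV} ($\sigma=1$) and \cite{DSV} ($\sigma=-1$), together with the one-phase theorem \cite{AC,DS}, in the following form.

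\begin{theorem}\label{t:flat}
Let $U$ be a minimizer, $x_0\in Reg(u,v)$ and $\beta<1/2$. There is a neighborhood of $x_0$ in which, for all minimizers $U'$ uniformly close to $U$, the two free boundaries are $C^{1,\beta}$ graphs and $u_i'$ is $C^{1,\beta}$ up to its free boundary, with uniform bounds.
\end{theorem}

Let $x_0$ be a threshold point of $U$. After a rigid motion we may assume that $x_0=0$ and $\nabla u_i(0)=\sqrt{\Lambda_i}\,e_N$. Let $H_1=\{y_N>0\}$ and $H_2=\{\sigma y_N>0\}$. We write $y=(y',y_N)$, $B_r^+=B_r\cap H_1$ and $B_r'=B_r\cap\{y_N=0\}$. The partial hodograph transform \cite{KN} of $U$ is the pair $\psi=(\psi_1,\psi_2)$ defined by
\[
u_i\big(y',y_N+\psi_i(y)\big)=\sqrt{\Lambda_i}\,y_N,\qquad y\in\overline{H_i}.
\]
After a dilation, $\psi_i$ is defined in $B_2\cap\overline{H_i}$ and its $C^{1,\alpha}$ norm is smaller than a fixed small constant. The same holds for all minimizers in a uniform neighborhood of $U$, and $\psi$ depends continuously on the minimizer in $C^{1,\alpha}$.

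We call these coordinates, together with this open set of minimizers, a \emph{chart}. By the Lindel\"of property there are countably many charts such that every threshold point of every minimizer corresponds to a point of $B'_{1/2}$ in one of them.

A \emph{pair} $d=(d_1,d_2)$ consists of functions $d_i$ defined on subsets of $\overline{H_i}$. Its jump is $[d]=\sigma(d_2-d_1)$ on $\{y_N=0\}$. A single function $h$ is identified with the pair $(h,h)$. In hodograph variables the energy density of $u_i$ is $2\Lambda_i(1+F(\nabla\psi_i))$, where
\[
F(\xi)=\frac{|\xi|^2}{2(1+\xi_N)},\qquad\text{and}\qquad 2\Lambda_i\,\partial_NF(\nabla\psi_i)=\Lambda_i-|\nabla u_i|^2 .
\]
Let $G=[\psi]$ be the gap between the free boundaries and let $\mu=\frac12(|\nabla v|^2-\Lambda_v)$. Both are continuous functions on $B_2'$. By \eqref{e:twophase}, for all pairs $\zeta\in H^1$ with compact support in $B_2$,
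\begin{equation}\label{e:system}
\sum_i\Lambda_i\int_{H_i}DF(\nabla\psi_i)\cdot\nabla\zeta_i=\int_{B_2'}\mu\,[\zeta],\qquad G\ge0,\quad\mu\ge0,\quad G\mu=0 .
\end{equation}
The threshold points are those where $G=\mu=0$. At these points $\nabla\psi_1=\nabla\psi_2$. Any two solutions of \eqref{e:system} satisfy
\begin{equation}\label{e:mono}
(\mu'-\mu)(G'-G)\le0 .
\end{equation}
Hence their difference satisfies the usual Caccioppoli inequality up to $\{y_N=0\}$.

Let $\eta$ be a polynomial on $\R^{N-1}$ of degree at most three, with $\nabla\eta(0)$ small. The Cauchy--Kovalevskaya theorem gives an analytic function $\Psi_\eta$, defined in a full neighborhood of $0$ and depending analytically on $\eta$, such that
\[
\diverg DF(\nabla\Psi_\eta)=0,\qquad \Psi_\eta=\eta\quad\text{and}\quad\partial_N\Psi_\eta=\sqrt{1+|\nabla\eta|^2}-1\quad\text{on }\{y_N=0\}.
\]
The last condition means that $\partial_NF(\nabla\Psi_\eta)=0$. Thus $\Psi_\eta$ solves \eqref{e:system} near $0$, with $G=\mu=0$.

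\subsection{Freezing the coefficients}\label{ss:freeze}
For a function or a pair $f$, we denote by $\|f\|_r$ and $|f|_r$ the $L^2$ and the $C^{1,\alpha}$ norms of $f(r\,\cdot)$ on the unit half-balls.

Let $A$ be a constant symmetric matrix close to the identity. Write $A=TT^\top$, with $T$ upper triangular and close to the identity, so that $T$ preserves $H_1$. To a pair $d$ we associate two functions on $H_1$:
\begin{equation}\label{e:wm}
w(d)=\sigma(\tilde d_2-\tilde d_1),\qquad m(d)=\Lambda_1\tilde d_1+\Lambda_2\tilde d_2,
\end{equation}
where $\tilde d_1(y)=d_1(Ty)$ and $\tilde d_2(y)=d_2(T(y',\sigma y_N))$. The system
\begin{equation}\label{e:frozen}
\sum_i\Lambda_i\int_{H_i}(A\nabla d_i+E_i)\cdot\nabla\zeta_i=\int_{\{y_N=0\}}\nu\,[\zeta]
\end{equation}
is equivalent to the two scalar equations
\begin{equation}\label{e:scalar}
\int_{H_1}(\nabla m+E')\cdot\nabla\zeta=0,\qquad\int_{H_1}(\nabla w+E'')\cdot\nabla\zeta=c\int_{\{y_N=0\}}(\nu\circ T)\,\zeta .
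\end{equation}
Here $c>0$, and $E',E''$ are linear combinations of the transforms of $E_1,E_2$. If $\nu\ge0$, $[d]\ge0$ and $\nu[d]=0$, we say that $w$ solves the thin obstacle problem with forcing $E''$. We use four known results.

\begin{itemize}
\item[(E1)] (Campanato.) Let $\gamma>0$, $\gamma\notin\N$, and suppose that $r\|E'\|_r\le Kr^\gamma$ for $r\le1$. Then there is a harmonic polynomial $P$, even in $y_N$ and of degree less than $\gamma$, such that $\|m-P\|_r\le C(K+\|m\|_1)r^\gamma$ for $r\le1$.
\item[(E2)] (Schauder.) We have $|m|_{1/2}\le C(\|m\|_1+\|E'\|_{C^{0,\alpha}(B_1^+)})$. The same estimate holds for the thin obstacle problem with forcing. Indeed, subtracting a solution of the Neumann problem reduces it to the estimate for $C^{1,\alpha}$ obstacles, $\alpha<1/2$; see \cite{RS}.
\item[(E3)] Let $q\ne0$ solve the thin obstacle problem without forcing. By Almgren's formula \cite{ACS}, $\log\|q\|_r$ is convex in $\log r$, and it is affine only if $q$ is homogeneous. The only possible degrees in $(1,3]$ are $3/2$, $2$ and $3$ \cite{ACS,FS}. In degree $3/2$, $q=c\re(y'\cdot e+iy_N)^{3/2}$ with $c>0$, $|e|=1$. In degree $2$, $q$ is a polynomial even in $y_N$ \cite{GP}. In degree $3$, it is a polynomial odd in $y_N$ \cite{FRS}.
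\item[(E4)] (Epiperimetric inequality, \cite{CSV}.) Let $S=\partial B_1\cap H_1$ and $W(f)=\int_{B_1^+}|\nabla f|^2-\frac32\int_Sf^2$. If $z\in H^1(B_1^+)$ is $3/2$-homogeneous and non-negative on $B_1'$, there is $h$, non-negative on $B_1'$ and equal to $z$ on $S$, with $W(h)\le(1-\eps_0)W(z)$. Here $\eps_0=\eps_0(N)>0$.
\end{itemize}

\section{Classification of the threshold points}\label{s:class}
The results of this section hold for all minimizers. In Section \ref{ss:order} we measure the order of a threshold point by comparing $\psi$ with the solutions $\Psi_\eta$. In Section \ref{ss:regular} we prove (A) and (B) near the non-degenerate points. The arguments adapt standard ones for the thin obstacle problem.

\subsection{The order of a threshold point}\label{ss:order}
We translate the point to the origin and define $w$ and $m$ using $A=D^2F(\nabla\psi_1(0))$.

\begin{proposition}\label{p:order}
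Let $0$ be a threshold point of $\psi$. There are $\kappa\in\{3/2,2\}\cup[3,7/2)$ and a polynomial $\eta$ of degree less than $\kappa$ such that $|\psi-\Psi_\eta|_r=O(r^\kappa)$. Moreover, there is a non-decreasing function $\omega$, with $\omega(0^+)=0$, such that:
\begin{itemize}
\item[(i)] if $\kappa=3/2$, then $\|w(\psi-\Psi_\eta)\|_r=r^{3/2+o(1)}$;
\item[(ii)] if $\kappa=2$, then $\{G=0\}\cap B_r'$ lies within distance $r\omega(r)$ of a hyperplane of $\R^{N-1}$, which may depend on $r$;
\item[(iii)] if $\kappa=3$, then $\mathcal H^{N-1}(\{G>0\}\cap B_r')\le\omega(r)r^{N-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
We only consider polynomials $\eta$ that agree with $\psi_1(\cdot,0)$ to first order at $0$. The pair $e=\psi-\Psi_\eta$ satisfies $[e]=G$ and solves \eqref{e:frozen} with $\nu=\mu$ and
\[
E_i=(A_i-A)\nabla e_i,\qquad A_i=\int_0^1D^2F(\nabla\Psi_\eta+t\nabla e_i)\,dt .
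\]
Since $A_i\in C^{0,\alpha}$ and $A_i(0)=A$, we have
\begin{equation}\label{e:forcing}
\|rE(r\,\cdot)\|_{C^{0,\alpha}}\le Cr^\alpha|e|_r .
\end{equation}
By (E2), $|e|_{r/8}\le C\|e\|_r+Cr^\alpha|e|_r$. Iterating finitely many times, we see that $\|e\|_r=O(r^\gamma)$ implies $|e|_r=O(r^\gamma)$.

Let $\kappa_0\ge1+\alpha$ be the supremum of the $\gamma<7/2$ for which $\|e\|_r=O(r^\gamma)$ for some $\eta$. If $\kappa_0>3$, any $\kappa\in(3,\kappa_0)$ will do. From now on we assume $\kappa_0\le3$.

\emph{Step 1: choice of $\eta$.} Take $\eta$ and $\gamma>\max\{1,\kappa_0-\alpha/2\}$ with $|e|_r=O(r^\gamma)$, and a non-integer $\gamma'\in(\kappa_0,\gamma+\alpha)$. By (E1), $\|m(e)-P\|_r=O(r^{\gamma'})$. Since $\|m(e)\|_r=O(r^\gamma)$, the polynomial $P$ is either zero or homogeneous of a degree $j\in\{2,3\}$ with $j\ge\gamma$.

In the second case we add to $\eta$ the trace of $P\circ T^{-1}/(\Lambda_1+\Lambda_2)$. The resulting change $h$ of $\Psi_\eta$ is analytic. It solves a linear equation whose matrix at $0$ is $A$, and its conormal derivative on $\{y_N=0\}$ is zero. Looking at its lowest order term, we find $h\circ T=P/(\Lambda_1+\Lambda_2)+O(|y|^{j+1})$. Since $j+1>\gamma'$, we may therefore assume that
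\[
|e|_r=O(r^\gamma),\qquad\|m(e)\|_r=O(r^{\gamma'}),\qquad\|rE(r\,\cdot)\|_{C^{0,\alpha}}=O(r^{\gamma'}).
\]

\emph{Step 2: the decay of $w=w(e)$.} Fix $\gamma''\in(\kappa_0,\gamma')$ and let $b_k=2^{k\gamma''}\|w\|_{2^{-k}}$. The ratios $\varrho_k=b_{k+1}/b_k$ are bounded. By the definition of $\kappa_0$, the sequence $(1+c)^{-k}b_k$ is unbounded for some $c>0$. Hence there are arbitrarily large $k$ with $b_k\ge1$ and $\varrho_k\ge1+c$.

The solution without forcing in $B_r^+$ with the boundary values of $w$ differs from $w$ by $O(r^{\gamma'})$ in the norm $\|\cdot\|_r$. Thus (E3) gives
\[
(b_{k+1}-\delta_k)_+^2\le(b_k+\delta_k)(b_{k+2}+\delta_k),\qquad\delta_k=C2^{-k(\gamma'-\gamma'')}.
\]
If $b_k\ge1$ and $\varrho_k\ge1$, this implies $\varrho_{k+1}\ge(1-C\delta_k)\varrho_k$. We start from a large index as above. By induction $\varrho_k\ge1$ from then on, so $\varrho_k$ converges to a limit $\varrho_\infty$, and $\varrho_k\le(1+C\delta_k)\varrho_\infty$. Define $\kappa$ by $\varrho_\infty=2^{\gamma''-\kappa}$. Then
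\[
\|w\|_r=O(r^\kappa),\qquad\|w\|_r=r^{\kappa+o(1)},\qquad\gamma\le\kappa\le\kappa_0 .
\]
In particular $|e|_r=O(r^\kappa)$.

\emph{Step 3: blow-up.} By (E2), every sequence $w(r_n\,\cdot)/\|w\|_{r_n}$ with $r_n\to0$ has a subsequence converging in $C^1_\loc(\overline{H_1})$ to a solution $q\ne0$ without forcing. By Step 2 and (E3), $q$ is $\kappa$-homogeneous. Hence $\kappa\in\{3/2,2,3\}$.

If $\kappa=2$, then $q(\cdot,0)$ is a non-zero, non-negative quadratic form. Its zero set lies in a hyperplane, and (ii) follows. If $\kappa=3$, then $\partial_Nq(\cdot,0)<0$ almost everywhere. Since $G=0$ where $\mu>0$, (iii) follows. Finally, we may drop the terms of $\eta$ of degree at least $\kappa$, as this changes $\Psi_\eta$ by $O(|y|^{\lceil\kappa\rceil})$.
\end{proof}

\subsection{Non-degenerate points}\label{ss:regular}

\begin{proposition}\label{p:regular}
In a fixed chart, for every threshold point $y\in B_1'$ there is $a=a(y)\in\R^{N-1}$ such that, for $|z|\le1/2$,
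\begin{equation}\label{e:expansion}
\big|G(y+z)-(a\cdot z)_+^{3/2}\big|\le C|z|^{\frac32+\eps},\qquad\mu(y+z)\ge C^{-1}|a|(a\cdot z)_-^{1/2}-C|z|^{\frac12+\eps}.
\end{equation}
The constants $C$ and $\eps=\eps(N)$ do not depend on $y$ or on the minimizer. Moreover:
\begin{itemize}
\item[(i)] the point $y$ is degenerate if and only if $a(y)=0$, and in this case $\kappa\ge2$;
\item[(ii)] $a$ is H\"older continuous in $y$, and jointly continuous in $y$ and in the minimizer;
\item[(iii)] properties (A) and (B) hold near every non-degenerate threshold point.
\end{itemize}
\end{proposition}

\begin{proof}
Let $y=0$, take $\eta$ affine, and put $w=w(\psi-\Psi_\eta)$ and $w_r=r^{-3/2}w(r\,\cdot)$. By \eqref{e:forcing}, the forcing of $w_r$ has $C^{0,\alpha}$ norm at most $Cr^{2\alpha-1/2}=Cr^{1/6}$. Hence $W(w_r)\le W(h)+Cr^{1/3}$ for every $h$ that equals $w_r$ on $S$ and is non-negative on $B_1'$. Let $z_r$ be the $3/2$-homogeneous extension of $w_r|_S$. We have the Weiss identity
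\[
r\frac d{dr}W(w_r)=(N+1)\big(W(z_r)-W(w_r)\big)+Z(r),\qquad Z(r)=\int_S|r\partial_rw_r|^2 .
\]

We first take $h=z_r$. By Proposition \ref{p:order} and (E2), the family $w_r$ is bounded in $C^{1,\alpha}$, so $\int_0Z(r)\,dr/r<\infty$. The limits of $w_r$ are therefore $3/2$-homogeneous solutions. It follows that $W(w_r)\to0$ and $W(w_r)\ge-Cr^{1/3}$.

We then take $h$ from (E4) and obtain $r\frac d{dr}W(w_r)\ge\eps_1W(w_r)+Z(r)-Cr^{1/3}$. Integrating, we get $\int_0^rZ(s)\,ds/s\le Cr^{\eps_2}$ with uniform constants. Thus $w_r$ converges in $L^2$, at a uniform power rate, to a $3/2$-homogeneous solution, possibly zero. By (E2) and interpolation, it converges at a power rate in $C^1$. This proves \eqref{e:expansion}. Together with Proposition \ref{p:order}(i) it also proves (i).

Let $y,\hat y$ be threshold points of two minimizers in the chart, with vectors $a,\hat a$. Comparing the two expansions on $|z|=\rho$ gives
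\[
|a-\hat a|^{3/2}\le C\Big(\rho^\eps+\frac{|y-\hat y|}\rho+\frac{\|G-\hat G\|_{L^\infty}}{\rho^{3/2}}\Big)\qquad\text{for }|y-\hat y|\le\rho\le\tfrac14 .
\]
This implies (ii).

Suppose now that $a(0)\ne0$. If $y,\hat y$ are threshold points near $0$, then \eqref{e:expansion} gives
\[
|a(y)\cdot(\hat y-y)|\le C|\hat y-y|^{1+2\eps/3}.
\]
Hence a line parallel to $a(0)$ contains at most one threshold point near $0$. By \eqref{e:expansion} at $0$, a short segment of such a line joins the disjoint open sets $\{\mu>0\}$ and $\{G>0\}$. It therefore contains exactly one threshold point, with $\mu>0$ on one side and $G>0$ on the other. So the threshold set is a differentiable graph with H\"older continuous normal $a/|a|$. The growth of $G$ follows from \eqref{e:expansion} at the nearest threshold point.
\end{proof}

\section{Differences of degenerate solutions}\label{s:diff}
When $\kappa>3$ we know nothing about the contact set, and the point may even have infinite order. We therefore need an estimate that uses only the sign condition \eqref{e:mono}. In Section \ref{ss:weighted} we show that there is such an estimate at every integer order of vanishing. At order two it gives $N$ slowly decaying solutions of the linearized problem (Section \ref{ss:slow}). At order three it gives the fast decay of differences (Section \ref{ss:fast}).

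Proving weighted positivity through a Mellin symbol is a classical method; see for instance \cite{Ei} for the fractional Laplacian. The choice of integer orders is suggested by the frequency gaps of Franceschini and Savin \cite{FS}.

\subsection{A weighted estimate at integer orders}\label{ss:weighted}

\begin{lemma}\label{l:sector}
Let $j\ge1$ be an integer and $\lambda=j+i\tau$, with $\tau\in\R\setminus\{0\}$. Let $\varphi\in H^1(S;\mathbb C)$ solve $-\Delta_S\varphi=\lambda(\lambda+N-2)\varphi$ in the open hemisphere $S$, with no boundary condition. Then, for some $c=c(N,j)>0$,
\[
\int_S\Big(|\nabla\varphi|^2+\big(\tau^2-j(j+N-2)\big)|\varphi|^2\Big)\ge c\min\{1,\tau^2\}\int_S|\varphi|^2 .
\]
\end{lemma}

\begin{proof}
We may assume $\tau>0$. We expand $\varphi$ in spherical harmonics of $y'/|y'|$; if $N=2$, this means taking its even and odd parts. Both sides are additive, so it suffices to consider
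\[
\varphi=Y(y')\,{}_2F_1\big(s,t;s+t+\tfrac12;|y'|^2\big),\qquad s=\frac{\ell-\lambda}2,\quad t=\frac{\ell+\lambda+N-2}2,
\]
where $Y$ is a homogeneous harmonic polynomial of degree $\ell$. By Gauss' connection formula at $|y'|=1$, on the equator we have $-\partial_N\varphi=\Sigma_\ell(\lambda)\varphi$, where
\begin{equation}\label{e:symbol}
\Sigma_\ell(\lambda)=2\,\mathsf g(\ell-\lambda)\,\mathsf g(\ell+\lambda+N-2),\qquad\mathsf g(z)=\frac{\Gamma(\frac{z+1}2)}{\Gamma(\frac z2)} .
\end{equation}
We claim that, uniformly in $\ell$,
\begin{equation}\label{e:phase}
|\arg\Sigma_\ell(j+i\tau)|\le\frac\pi2-c\min\{1,\tau\}.
\end{equation}
For $x\ge1$ the product formula for $\Gamma$ gives
\[
\vartheta(x,\tau)\coloneqq\arg\mathsf g(x+i\tau)=\sum_{n\ge0}(-1)^n\arctan\frac\tau{x+n}\in\Big(0,\frac\pi2\Big).
\]
Moreover, $\mathsf g(z)\sim(z/2)^{1/2}$ as $|z|\to\infty$ with $\re z\ge1$. Hence $\vartheta\le\pi/2-c$ for all $x\ge1$ and $\tau>0$. For fixed $x$ we also have $\vartheta(x,\tau)\ge c_x\min\{1,\tau\}$, because $\partial_\tau\vartheta(x,0)>0$ and $\vartheta(x,+\infty)=\pi/4$.

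If $\ell>j$, then $\arg\Sigma_\ell=\vartheta(\ell+j+N-2,\tau)-\vartheta(\ell-j,\tau)$, and \eqref{e:phase} follows. For the finitely many $\ell\le j$ we use the reflection formula $\mathsf g(z)=\tan(\pi z/2)\,\mathsf g(1-z)$ with $z=\ell-j-i\tau$. Since $\ell-j$ is an integer, $\tan(\pi z/2)$ equals $-i\tanh(\pi\tau/2)$ or $-i\coth(\pi\tau/2)$. Therefore
\[
\arg\Sigma_\ell=-\frac\pi2+\vartheta(1+j-\ell,\tau)+\vartheta(\ell+j+N-2,\tau),
\]
and \eqref{e:phase} follows again.

The left-hand side in the statement is the real part of
\[
I=\int_S\big(|\nabla\varphi|^2-\lambda(\lambda+N-2)|\varphi|^2\big)=\Sigma_\ell(\lambda)\int_{\partial S}|\varphi|^2 .
\]
By \eqref{e:phase}, $\re I\ge c\min\{1,\tau\}|\im I|$. Since $|\im I|=(2j+N-2)\tau\int_S|\varphi|^2$, the lemma follows.
\end{proof}

Fix $j$. For a function or a vector field $f$ on $H_1$ we set
\[
f^\flat(t,\xi)=e^{-jt}f(e^t\xi)\quad\text{on }\R\times S,\qquad b_k(f)=\|f^\flat\|_{L^2((k-1,k)\times S)}\quad\text{for }k\in\mathbb Z .
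\]

\begin{proposition}\label{p:weighted}
Let $j\ge1$ be an integer and let $\delta,M>0$. Suppose that $w^\flat\in H^1(\R\times S)$, that $\diverg(\nabla w+E)=f$ in $H_1$, and that
\begin{equation}\label{e:sign}
\int_{H_1}\big((\nabla w+E)\cdot\nabla(\rho w)+f\rho w\big)\le0\qquad\text{for all }0\le\rho\in C_c^\infty(\R^N\setminus\{0\}).
\end{equation}
If $b_0(w)\le M$ and $b_k(|y|E)+b_k(|y|^2f)\le Me^{-\delta|k|}$ for all $k$, then
\[
b_k(w)\le C(N,j,\delta)\,M\,(1+|k|)^{1/2}\qquad\text{for all }k\in\mathbb Z.
\]
\end{proposition}

\begin{proof}
Let $\rho_0=|y|^{2-N-2j}$ and
\[
\mathsf B(w,\zeta)=\int_{H_1}\nabla w\cdot\nabla(\rho_0\zeta),\qquad\mathsf L(\zeta)=-\int_{H_1}\big(E\cdot\nabla(\rho_0\zeta)+f\rho_0\zeta\big).
\]
In terms of $w^\flat$ and $\zeta^\flat$, the form $\mathsf B$ is bounded on $H^1(\R\times S)$ and its coefficients do not depend on $t$. Moreover,
\begin{equation}\label{e:B}
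\mathsf B(\zeta,\zeta)=\int_{\R\times S}\big(|\partial_t\zeta^\flat|^2+|\nabla_\xi\zeta^\flat|^2-j(j+N-2)|\zeta^\flat|^2\big).
\end{equation}
Write $b_k=b_k(w)$. Using cutoffs of $\rho_0$ in \eqref{e:sign}, we obtain $\mathsf B(w,w)\le\mathsf L(w)$ and the Caccioppoli inequality
\begin{equation}\label{e:cacc}
\|w^\flat\|_{H^1((k-1,k)\times S)}\le C(b_{k-1}+b_k+b_{k+1}+M).
\end{equation}

We remove the source by solving the Robin problem
\[
\mathsf B(w_1,\zeta)+\int_{\{y_N=0\}}\frac{\rho_0}{|y|}\,w_1\zeta=\mathsf L(\zeta)\qquad\text{for all }\zeta .
\]
The degrees of the homogeneous harmonic functions with this boundary condition are real and form a discrete set. This set does not contain $j$, because $\Sigma_\ell(j)\in[0,\infty]$ for all $\ell$ by \eqref{e:symbol}, so $\Sigma_\ell(j)\ne-1$. Expanding in the Robin eigenfunctions of $S$, we get ordinary differential equations in $t$ whose characteristic roots are real and bounded away from zero. After decreasing $\delta$, we thus find a solution with
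\[
\|w_1^\flat\|_{H^1((k-1,k)\times S)}\le CMe^{-\delta|k|}.
\]
The function $w_0=w-w_1$ is harmonic in $H_1$. Expanding the square and using \eqref{e:cacc},
\[
\mathsf B(w_0,w_0)\le\mathsf L(w)-\mathsf B(w,w_1)-\mathsf B(w_1,w)+\mathsf B(w_1,w_1)\le CM^2+CM\sum_ke^{-\delta|k|}b_k .
\]

For almost every $\tau$, the Fourier transform in $t$ of $w_0^\flat$ satisfies the hypothesis of Lemma \ref{l:sector}. Since $|e^{i\tau}-1|^2\le4\min\{1,\tau^2\}$, Plancherel's theorem and \eqref{e:B} give
\[
\sum_k\big(b_{k+1}(w_0)-b_k(w_0)\big)^2\le\|w_0^\flat(\cdot+1,\cdot)-w_0^\flat\|^2_{L^2(\R\times S)}\le C\,\mathsf B(w_0,w_0).
\]
Let $X^2=\sum_k(b_{k+1}-b_k)^2$, which is finite. Then $b_k\le M+|k|^{1/2}X$. The last two estimates give $X^2\le CM^2+CMX$, and so $X\le CM$.
\end{proof}

The proposition can be localized. Suppose that $w$ satisfies the equation and \eqref{e:sign}, with $f=0$, near the support of a cutoff function $\chi$. Then $\chi w$ satisfies them in all of $H_1$, with $E$ replaced by $\chi E-w\nabla\chi$ and with $f=\nabla\chi\cdot(\nabla w+E)$. The gradient appearing in $f$ is controlled by the Caccioppoli inequality.

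\subsection{Slowly decaying solutions}\label{ss:slow}
Let $\mathcal C\subset\{y_N=0\}$ be closed. We denote by $H_{\mathcal C}$ the closure in $H^1_\loc$, up to $\{y_N=0\}$, of the smooth functions that vanish near $\mathcal C$. It contains the continuous $H^1$ functions that vanish on $\mathcal C$. We say that $\varphi\in H_{\mathcal C}$ is \emph{$\mathcal C$-harmonic} in $B_R^+$ if $\int\nabla\varphi\cdot\nabla\zeta=0$ for all $\zeta\in H_{\mathcal C}$ with compact support in $B_R$.

\begin{lemma}\label{l:slow}
For every closed set $\mathcal C\subset\overline{B_1'}$ there is an $N$-dimensional space of $\mathcal C$-harmonic functions in $B_1^+$ whose elements satisfy
\[
\|\varphi\|_\theta\ge c(N)\,\theta^{9/4}\|\varphi\|_1\qquad\text{for all }\theta\in(0,1).
\]
\end{lemma}

\begin{proof}
For $1\le n\le N-1$, consider the $\mathcal C$-harmonic function in $B_R^+$ that equals $y_n$ on $\partial B_R$. By the maximum principle it differs from $y_n$ by at most $1$. Letting $R\to\infty$, we obtain a $\mathcal C$-harmonic function $\varphi_n=y_n+O(1)$ in $H_1$.

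Next we take the boundary value $1$ and divide the solution by its value at $2e_N$. By the Harnack inequality and the maximum principle, a subsequence converges to a positive $\mathcal C$-harmonic function $\varphi_0$. Its even reflection is positive and harmonic outside $\overline{B_1}$, so $\varphi_0=O(\log|y|)$ at infinity. The functions $\varphi_0,\dots,\varphi_{N-1}$ are linearly independent.

Let $\varphi$ be in their span. Let $\chi$ vanish in $B_{1/4}$ and equal $1$ outside $B_{1/2}$. Since $\varphi$ grows at most linearly, Proposition \ref{p:weighted} applies to $\chi\,\varphi(\theta\,\cdot)$ with $j=2$ and $M=C\|\varphi\|_\theta$. It gives
\[
\|\varphi\|_1\le C\theta^{-2}(1+|\log\theta|)^{1/2}\|\varphi\|_\theta .\qedhere
\]
\end{proof}

\subsection{Fast decay of differences}\label{ss:fast}
Let $\kappa\in\{2\}\cup[3,7/2)$, let $L$ be large, and let $\omega$ be a modulus. We denote by $\mathcal D(\kappa,L,\omega)$ the class of horizontal translates $\psi$ of solutions in a chart that have a threshold point at $0$ and satisfy:
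\begin{itemize}
\item $|\psi-\Psi_\eta|_r\le Lr^\kappa$ for $r\le1/L$, where $\eta$ has degree less than $\kappa$ and coefficients bounded by $L$;
\item condition (ii) or (iii) of Proposition \ref{p:order} for $r\le1/L$, if $\kappa=2$ or $\kappa=3$ respectively.
\end{itemize}
From now on we set
\begin{equation}\label{e:gamma}
\gamma=\tfrac32\quad\text{if }\kappa=2,\qquad\gamma=\tfrac52\quad\text{if }\kappa\ge3 .
\end{equation}

\begin{proposition}\label{p:fast}
There are $C_\ast,r_0>0$, depending only on $N,\Lambda_1,\Lambda_2,\kappa,L,\omega$, such that all $\psi,\psi'\in\mathcal D(\kappa,L,\omega)$ satisfy
\[
\|w(\psi'-\psi)\|_{\theta r}\le C_\ast\theta^\gamma\,\|\psi'-\psi\|_r\qquad\text{for }0<r\le\theta\le r_0 .
\]
Here $w$ is defined using $A=\int_0^1D^2F\big((1-t)\nabla\psi_1(0)+t\nabla\psi'_1(0)\big)\,dt$.
\end{proposition}

\begin{proof}
We replace $\psi$ and $\eta$ by $\psi(r\,\cdot)/r$ and $\eta(r\,\cdot)/r$, and do the same with $\psi'$ and $\eta'$. The coefficients of degree two and three of $\eta,\eta'$ are now $O(r)$. If $r_0$ is small, $\Psi_\eta$ and $\Psi_{\eta'}$ are defined in $B_2$. Let
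\[
d=\psi'-\psi,\qquad h=\Psi_{\eta'}-\Psi_\eta,\qquad e=d-h,
\]
and let $s$ be the norm of the polynomial $\eta'-\eta$. Then $\|h\|_{C^4(B_1)}\le Cs$ and $|e|_\rho=O(\rho^\kappa)$. The implicit constant in the last bound is not controlled by $\|d\|_1$.

Write $DF(\nabla\psi_i')-DF(\nabla\psi_i)=A_i\nabla d_i$ and $DF(\nabla\Psi_{\eta'})-DF(\nabla\Psi_\eta)=\bar A\nabla h$, where $A_i$ and $\bar A$ are the usual averages of $D^2F$. Then
\[
\bar A(0)=A,\qquad|\nabla\bar A|\le Cr,\qquad|A_i-\bar A|\le C|y|^{\kappa-1}.
\]
The pair $e$ satisfies $[e]=G'-G$ and solves \eqref{e:frozen} with $\nu=\mu'-\mu$ and $E_i=(A_i-A)\nabla e_i+(A_i-\bar A)\nabla h$. By \eqref{e:mono} it satisfies the Caccioppoli inequality. Hence, for $\rho\le1/2$,
\begin{equation}\label{e:Ediff}
\rho\|\nabla e\|_\rho\le C\big(\|e\|_{2\rho}+s\rho^\kappa\big),\qquad\rho\|E\|_\rho\le C\big(\rho\|e\|_{2\rho}+s\rho^\kappa\big).
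\end{equation}

\emph{Step 1.} We claim that
\begin{equation}\label{e:step1}
\|e\|_\rho\le C\rho^\gamma\big(\|e\|_1+s\big)\qquad\text{for }\rho\le1 .
\end{equation}
The supremum $\Theta$ of $\rho^{-\gamma}\|e\|_\rho$ is finite and attained, because $\kappa>\gamma$. If the claim fails, there is a sequence of examples with $\|e\|_1+s=o(\Theta)$. The maximizing radii $\rho_n$ then tend to zero. By \eqref{e:Ediff}, a subsequence of $e(\rho_n\,\cdot)/(\Theta\rho_n^\gamma)$ converges, weakly in $H^1_\loc$ and strongly in $L^2_\loc$, to a pair $e_\infty$ with
\begin{equation}\label{e:growth}
\|e_\infty\|_1=1,\qquad\|e_\infty\|_R\le R^\gamma\quad\text{for all }R>0 .
\end{equation}
The rescaled forcing tends to zero, and we may assume that the matrices $A$ converge.

Since $\gamma\notin\N$, an entire harmonic function with the growth in \eqref{e:growth} is zero. The function $m(e_\infty)$ is harmonic with zero Neumann condition, so it vanishes. To reach a contradiction we show that $w_\infty=w(e_\infty)$ vanishes too.

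If $\kappa=2$, then $\nu$ is supported in the union of the two contact sets. By Proposition \ref{p:order}(ii), in every ball $w_\infty$ satisfies the Neumann condition outside two affine subspaces of dimension $N-2$. These have zero capacity, so they are removable for $H^1$ solutions. Hence $w_\infty=0$.

If $\kappa=3$, Proposition \ref{p:order}(iii) and the convergence of traces show that $w_\infty=0$ on $\{y_N=0\}$. By odd reflection, $w_\infty=0$.

If $\kappa>3$, we apply Proposition \ref{p:weighted} with $j=3$ to $\chi\,w(e)$, where $\chi\in C_c^\infty(B_{1/8})$ equals $1$ near $0$. We have $(\chi w(e))^\flat\in H^1$ because $|e|_\rho=O(\rho^\kappa)$. The sign condition follows from \eqref{e:mono}. By \eqref{e:Ediff} we have $\rho\|E\|_\rho\le C\Theta\rho^\kappa$, so we can take $\delta=\kappa-3$ and $M=C\Theta$. We obtain
\[
\|w(e)\|_\rho\le C\Theta\rho^3(1+|\log\rho|)^{1/2}
\]
for small $\rho$, with a uniform constant. Again $w_\infty=0$, and \eqref{e:step1} is proved.

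\emph{Step 2.} We claim that $s\le C\|d\|_1$. Let $n$ be the largest integer less than $\kappa$. There is $\gamma_1>n$ such that, for small $\rho$,
\[
\|m(e)\|_\rho\le C\rho^{\gamma_1}\big(\|d\|_1+s\big).
\]
For $\kappa\in\{2,3\}$ this is \eqref{e:step1}. For $\kappa>3$ it holds with $\gamma_1=\kappa$ by \eqref{e:Ediff}, \eqref{e:step1} and (E1); the polynomial in (E1) is zero because $\|m(e)\|_\rho=O(\rho^\kappa)$.

The trace of $m(h)$ on $\{y_N=0\}$ is $(\Lambda_1+\Lambda_2)(\eta'-\eta)\circ T$. Hence the Taylor polynomial of $m(h)$ of degree $n$ has norm at least $cs$. Since $m(h)=m(d)-m(e)$, we get
\[
cs\rho^n-Cs\rho^{n+1}\le\|m(h)\|_\rho\le C\rho^{-N/2}\|d\|_1+Cs\rho^{\gamma_1}.
\]
The claim follows by fixing a small $\rho$.

\emph{Step 3.} By the first two steps, $\|w(e)\|_\theta\le C\theta^\gamma\|d\|_1$. It remains to estimate $w(h)$. It is zero if $\sigma=1$, and it is twice the odd part in $y_N$ of $\tilde h=h\circ T$ if $\sigma=-1$.

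On $\{y_N=0\}$ we have $\bar A\nabla h\cdot e_N=0$. This identity and its tangential derivatives give $\partial_N\tilde h(0)=0$ and $|\partial_l\partial_N\tilde h(0)|\le Crs$ for $l<N$. As $r\le\theta$, we conclude that $\|w(h)\|_\theta\le C(r\theta^2+\theta^3)s\le C\theta^3\|d\|_1$.
\end{proof}

\section{Dependence on the boundary data}\label{s:data}
In this section we show that, for almost every datum, any local solution of the linearized problem can be approximated by derivatives of the minimizer with respect to the data. The final step is the duality argument of Lax \cite{Lax}, which needs a Green operator for the linearized problem in all of $D$.

The functional is not convex, and there is no evident boundary condition for the linearization at the singular points of the free boundary. We therefore construct the Green operator from the derivatives of the minimizer. Its symmetry comes from Alexandrov's theorem, and its positivity from \eqref{e:modular}. The use of points of differentiability to linearize a unilateral constraint goes back to Mignot \cite{Mi}.

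\subsection{The family of perturbations}\label{ss:family}
A \emph{bump} is a function equal to $\exp\big(-K_0/(1-|x-x_0|^2/\rho^2)\big)$ in $B_\rho(x_0)$ and to zero elsewhere, with $x_0$ and $\rho$ rational. We fix $K_0=K_0(N)$ so large that its Laplacian is positive for $\rho/4\le|x-x_0|<\rho$.

Fix $g\in\mathcal G$. For $i=1,2$, consider the pairs whose $i$-th component is the trace on $\partial D$ of a bump, non-zero and compactly supported in $\{g_i\ne0\}$, and whose other component is zero. We list all these pairs, multiplied by positive constants, as $\phi_1,\phi_2,\dots$

We choose the constants so small that $\|\phi_k\|_{C^k}\le2^{-k}$ and $\sum_k(\phi_k)_i\le|g_i|/3$. If $\sigma=1$ we also require $\sum_k(\phi_k)_i\le(g_1-g_2)/3$. Then $p\mapsto g_p$ is continuous from $\mathcal P$ to $\mathcal G$, and the sets $\{(g_p)_i\ne0\}$ do not depend on $p$. Let $\mathcal Q=\bigcup_n\R^n$ be the space of finitely supported sequences, and write $\phi_q=\sum_kq_k\phi_k$ for $q\in\mathcal Q$.

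Let $U$ be a minimizer with datum $g_p$. The sets
\[
\widetilde\Omega_i=\Omega_i\cup\{|x|\ge1:\ g_i(x/|x|)\ne0\}
\]
are open, and each of their components meets $\R^N\setminus\overline D$. We regard pairs as functions on the disjoint union $\widetilde\Omega$ of $\widetilde\Omega_1$ and $\widetilde\Omega_2$. We denote by $\Omega$ and $\widehat\Omega$ its parts lying over $D$ and over $\overline D$. Let $\mathcal T$ be the span of the bumps supported in $\widetilde\Omega$. The trace of any $\chi\in\mathcal T$ equals $\phi_{q(\chi)}$ for some $q(\chi)\in\mathcal Q$.

\begin{lemma}\label{l:bumps}
\begin{itemize}
\item[(i)] Let $O\subset\widetilde\Omega$ be an open set, each component of which meets $\R^N\setminus\overline D$. A signed Radon measure on $O\cap\widehat\Omega$ that annihilates $\Delta\chi$ for all $\chi\in\mathcal T$ supported in $O$ is zero.
\item[(ii)] For every compact $K\subset\widehat\Omega$ there is $\chi_K\in\mathcal T$ with $\Delta\chi_K\ge0$ in $\widehat\Omega$ and $\Delta\chi_K\ge1$ on $K$.
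\end{itemize}
\end{lemma}

\begin{proof}
(i) Extend the measure by zero to $O$. Its mollifications by bumps are harmonic, so it is a harmonic function in $O$. It vanishes on an open subset of each component, and hence everywhere.

(ii) Call a point of $\widetilde\Omega$ good if it lies outside $\overline D$, or if $\Delta\chi>0$ at that point for some $\chi\in\mathcal T$ with $\Delta\chi\ge0$ in $\widehat\Omega$. The good points form an open set, and by taking finite sums it suffices to show that all points are good.

Suppose that a bump is supported in $\widetilde\Omega$ and that $\overline{B_{\rho/4}(x_0)}$ consists of good points. Adding to the bump a large multiple of a finite sum as above, we see that $B_\rho(x_0)$ consists of good points. Hence the good set is also closed in $\widetilde\Omega$. Since it meets every component, it is all of $\widetilde\Omega$.
\end{proof}

\subsection{Differentiability}
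Let $\mathcal M(p)$ be the minimum of $\mathcal F$ with datum $g_p$. We extend each $\phi_k$ to a smooth pair in $\overline D$ supported very close to the support of its trace. By the uniform H\"older continuity of minimizers, adding a small multiple of this extension to a minimizer preserves the constraint and the sets $\Omega_i$. Thus, for any minimizer $U$ with datum $g_p$ and all small $q\in\R^n$,
\[
\mathcal M(p+q)\le\mathcal M(p)+2\int_D\nabla U\cdot\nabla\phi_q+\int_D|\nabla\phi_q|^2 .
\]
Hence $\mathcal M$ is semiconcave in the first $n$ variables, and each minimizer provides a supergradient.

By the theorems of Alexandrov and Mignot (see \cite{AA}), the superdifferential of a semiconcave function is single-valued and differentiable at almost every point, with a symmetric differential. We call $p$ \emph{regular} if this holds at $p$ for every $n$. By Fubini's theorem, the regular parameters form a Borel set of full measure. In the rest of this section $p$ is regular.

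The minimizer $U=U_p$ is unique. Indeed, two minimizers $U,U'$ give the same supergradient. Hence $\int_D(U'-U)\Delta\chi=0$ for all bumps $\chi$ supported in $\widetilde\Omega\cap\widetilde\Omega'$. Let $O$ be the union of the components of this set that meet $\R^N\setminus\overline D$. By Lemma \ref{l:bumps}(i), $U=U'$ on $O\cap\Omega$. It follows that $O$ is relatively closed in both $\widetilde\Omega$ and $\widetilde\Omega'$. So it equals both, and $U=U'$.

In particular, any minimizers $U'$ with data $g_{p+q}$ converge uniformly to $U$ as $q\to0$ in $\R^n$. Given $\chi\in\mathcal T$, they are eventually harmonic on the support of $\chi-\phi_{q(\chi)}$. Therefore there is a symmetric bilinear form $\mathcal A$ on $\mathcal Q$ such that
\begin{equation}\label{e:alex}
\int_D\nabla(U'-U)\cdot\nabla\chi=\mathcal A\big(q,q(\chi)\big)+o(|q|)\qquad\text{for every }\chi\in\mathcal T .
\end{equation}

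We now describe the linearized problem in a chart containing $U$. We ignore the dilation in the definition of the chart, which only affects constant factors. For a function $z$ on $\Omega$ we set
\[
z_i^\sharp(y)=-\frac{z_i}{\partial_Nu_i}\big(y',y_N+\psi_i(y)\big).
\]
Let $\mathcal C=\{G=0\}$. Let $\mathcal V$ be the space of $H^1_\loc$ pairs $Z$ for which $Z_2(y',\sigma y_N)-Z_1(y)$ belongs to $H_{\mathcal C}$; this is a condition on $[Z]$ only. A change of variables gives
\[
\mathsf Q(z^\sharp,\zeta^\sharp)\coloneqq\sum_i\Lambda_i\int_{H_i}D^2F(\nabla\psi_i)\nabla z_i^\sharp\cdot\nabla\zeta_i^\sharp\,dy
=\sum_i\int_{\Omega_i}(\partial_Nu_i)^2\,\nabla\frac{z_i}{\partial_Nu_i}\cdot\nabla\frac{\zeta_i}{\partial_Nu_i}\,dx .
\]
We say that $Z\in\mathcal V$ \emph{solves the linearized problem with source $f$} if $\mathsf Q(Z,\zeta^\sharp)=\int_\Omega f\zeta$ for all compactly supported $\zeta^\sharp\in\mathcal V$. Since $\partial_Nu_i$ is harmonic, $\chi^\sharp$ solves it with source $-\Delta\chi$ for every $\chi\in\mathcal T$.

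\begin{lemma}\label{l:local}
Let $d$ be a pair in $B_1$ such that $\|\nabla d\|_{L^2(B_s)}\le C(t-s)^{-1}\|d\|_{L^2(B_t)}$ for all $s<t<1$. Suppose that $|d_i|\le\bar d_i$, where $\bar d_i$ solves a uniformly elliptic equation $\diverg(A_i\nabla\bar d_i)=0$ in $B_1\cap H_i$. Then $\|d\|_{H^1(B_{1/4})}\le CK$, where $K=\bar d_1(e_N/2)+\bar d_2(\sigma e_N/2)$.
\end{lemma}

\begin{proof}
A Harnack chain gives $\bar d_i\le CK|y_N|^{-M}$ in $B_{3/4}$, for some $M$. Let $s<t\le1/2$ and $\delta\le(t-s)/4$. Integrating along vertical segments of length $\delta$, we find
\[
\|d\|_{L^2(B_s)}\le C\delta\|\nabla d\|_{L^2(B_{s+\delta})}+CK\delta^{-M}\le\frac{C\delta}{t-s}\|d\|_{L^2(B_t)}+CK\delta^{-M}.
\]
We choose $\delta$ so that $C\delta/(t-s)=1/2$, and conclude by the standard iteration lemma.
\end{proof}

\begin{proposition}\label{p:diff}
There is a linear map $q\mapsto\dot U_q$ on $\mathcal Q$ with the following properties.
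\begin{itemize}
\item[(i)] If $U'$ is any minimizer with datum $g_{p+q}$, then $U'-U=\dot U_q+o(|q|)$ in $C^1_\loc(\widehat\Omega)$ as $q\to0$ in $\R^n$.
\item[(ii)] In every chart containing $U$, the hodograph transforms satisfy $\psi'-\psi=\dot U_q^\sharp+o(|q|)$ in $L^2_\loc(B_2)$. Moreover, $\dot U_q^\sharp$ solves the linearized problem with zero source.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\bar q=(1,\dots,1)\in\R^n$. By \eqref{e:lattice} there are minimizers $U^\pm$, with data $g_{p\pm|q|\bar q}$, such that both $U$ and $U'$ lie between $U^-$ and $U^+$. For every compact $K\subset\widehat\Omega$, an integration by parts and \eqref{e:alex} give
\[
\int_K(U^+-U^-)\le\int_D(U^+-U^-)\,\Delta\chi_K=O(|q|).
\]
By the estimates for harmonic functions, $(U^+-U^-)/|q|$ and $(U'-U)/|q|$ are locally bounded in $C^2(\widehat\Omega)$.

Let $z$ be a limit of $(U'-U)/|q|$ along a sequence with $q/|q|\to q_0$. It is harmonic, has trace $\phi_{q_0}$, and satisfies $\int_D\nabla z\cdot\nabla\chi=\mathcal A(q_0,q(\chi))$ for all $\chi\in\mathcal T$. By Lemma \ref{l:bumps}(i) these conditions determine $z$, and they are linear in $q_0$. This proves (i).

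In a chart, we apply Lemma \ref{l:local} on small balls to $d=\psi'-\psi$ and $\bar d=\psi^--\psi^+$. We see that $d/|q|$ is bounded in $H^1_\loc(B_2)$. By (i) its weak limit is $Z=\dot U_{q_0}^\sharp$, which gives the expansion in (ii).

The function $\sigma(d_2(y',\sigma y_N)-d_1(y))$ is continuous and equals $G'\ge0$ on $\mathcal C$. So its negative part belongs to $H_{\mathcal C}$. This property passes to the weak limit $Z$. It also holds for $-Z=\dot U^\sharp_{-q_0}$, and therefore $Z\in\mathcal V$.

Finally, let $\zeta$ be a test pair such that $[\zeta]$ vanishes near $\mathcal C$. Then $\mu[\zeta]=\mu'[\zeta]=0$ for small $q$. Subtracting the two equations \eqref{e:system} and passing to the limit, we get $\mathsf Q(Z,\zeta)=0$. Such pairs are dense among the test pairs in $\mathcal V$.
\end{proof}

\subsection{The Green operator}

\begin{lemma}\label{l:green}
There is a linear operator $\mathcal R:C_c(\widehat\Omega)\to C(\widehat\Omega)$ such that:
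\begin{itemize}
\item[(i)] $\mathcal R(\Delta\chi)=\dot U_{q(\chi)}-\chi$ for all $\chi\in\mathcal T$;
\item[(ii)] $\mathcal Rf\ge0$ if $f\ge0$;
\item[(iii)] $\int_\Omega f'\,\mathcal Rf=\int_\Omega f\,\mathcal Rf'$;
\item[(iv)] in every chart containing $U$, $(\mathcal Rf)^\sharp$ solves the linearized problem with source $f$.
\end{itemize}
\end{lemma}

\begin{proof}
We first prove a maximum principle: if $\chi\in\mathcal T$ and $\Delta\chi\ge0$ in $\Omega$, then $\dot U_{q(\chi)}\ge\chi$.

For small $s>0$ let $U'$ be a minimizer with datum $g_{p+sq(\chi)}$. Set $\bar U=U'-s\chi$ and $V=\bar U\vee U$; both have datum $g_p$. On the support of $\chi_i$ we have $u_i\ne0$, and also $u>v$ if $\sigma=1$. Since $U'\to U$ uniformly, adding or subtracting $s\chi$ affects neither the constraint nor the positivity sets of these pairs. The minimality of $U'$ gives
\[
0\le\mathcal F(V+s\chi)-\mathcal F(\bar U+s\chi)=\mathcal F(V)-\mathcal F(\bar U)-2s\int_D(V-\bar U)\Delta\chi\le\mathcal F(V)-\mathcal F(\bar U).
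\]
By \eqref{e:modular}, $\mathcal F(\bar U\wedge U)\le\mathcal F(U)$. Since $U$ is the unique minimizer, $\bar U\ge U$. We divide by $s$ and let $s\to0$.

It follows that (i) defines a positive linear operator on the space $\{\Delta\chi|_{\widehat\Omega}:\chi\in\mathcal T\}$. It satisfies (iv) by Proposition \ref{p:diff}. It satisfies (iii) because $\mathcal R(\Delta\chi)$ vanishes on $\partial D$, so that
\[
\int_\Omega\Delta\chi'\,\mathcal R(\Delta\chi)=-\mathcal A\big(q(\chi),q(\chi')\big)+\int_\Omega\nabla\chi\cdot\nabla\chi' .
\]

Let $f\in C_c(\widehat\Omega)$. Choose an open set $O\Subset\widetilde\Omega$ as in Lemma \ref{l:bumps}(i) that contains its support. By that lemma and the Hahn--Banach theorem, $f$ is the uniform limit on $\widehat\Omega$ of functions $\Delta\chi_n$, with $\chi_n\in\mathcal T$ supported in $O$. Let $K=\overline O\cap\widehat\Omega$. By positivity,
\[
|\mathcal R(\Delta\chi)|\le\|\Delta\chi\|_{L^\infty(\Omega)}\,\mathcal R(\Delta\chi_K)\qquad\text{for all $\chi\in\mathcal T$ supported in }O .
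\]
Hence $\mathcal R(\Delta\chi_n)$ converges locally uniformly to a limit $\mathcal Rf$, which does not depend on the choices made. In a chart, $(\mathcal R\Delta\chi_K)^\sharp\in L^2_\loc(B_2)$. So the convergence also holds in $L^2_\loc(B_2)$, and in $H^1_\loc(B_2)$ by the Caccioppoli inequality. Properties (ii)--(iv) pass to the limit.
\end{proof}

\subsection{Runge approximation}

\begin{proposition}\label{p:runge}
Let $B_{4r}$ be a ball centered on $\{y_N=0\}$ and compactly contained in the domain of a chart for $U$. If $Z$ solves the linearized problem with zero source in $B_{4r}$, then $Z$ belongs to the closure of $\{\dot U_q^\sharp:q\in\mathcal Q\}$ in $L^2(B_r)$.
\end{proposition}

\begin{proof}
Let $\Omega^r\subset\Omega$ be the image of the two open half-balls of radius $r$, and write $Z=\zeta^\sharp$. Let $f\in L^2(\Omega^r)$ satisfy $\int f\dot U_q=0$ for all $q\in\mathcal Q$. We have to show that $\int f\zeta=0$.

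Take $f_n\in C_c(\Omega^r)$ converging to $f$ in $L^2$. Set $z_n=\mathcal Rf_n$ and $\bar z_n=\mathcal R|f_n|$, so that $|z_n|\le\bar z_n$. For every $0\le f'\in C_c(\widehat\Omega)$,
\[
\int_\Omega f'\bar z_n=\int_\Omega|f_n|\,\mathcal Rf'\le\|f_n\|_{L^2}\|\mathcal Rf'\|_{L^2(\Omega^r)} .
\]
Thus $\bar z_n$ and $z_n$ are bounded in $L^1_\loc(\widehat\Omega)$.

Let $O=\widetilde\Omega\setminus\overline{\Omega^r}$. Since half-annuli are connected, every component of $O$ meets $\R^N\setminus\overline D$. If $\chi\in\mathcal T$ is supported in $O$, then
\[
\int_\Omega z_n\Delta\chi=\int_\Omega f_n\big(\dot U_{q(\chi)}-\chi\big)=\int_\Omega f_n\dot U_{q(\chi)}\longrightarrow0 .
\]
By Lemma \ref{l:bumps}(i), $z_n\to0$ weakly as measures in $O\cap\widehat\Omega$.

The sources vanish outside $B_r$. By Lemma \ref{l:local} and interior estimates, $z_n^\sharp$ is therefore bounded in $H^1(B_{3r}\setminus B_{2r})$, and so it tends weakly to zero there. Let $\rho\in C_c^\infty(B_{3r})$ equal $1$ on $B_{2r}$. Then
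\[
\int f_n\zeta=\mathsf Q(z_n^\sharp,\rho Z)-\mathsf Q(Z,\rho z_n^\sharp)=\sum_i\Lambda_i\int_{H_i}D^2F(\nabla\psi_i)\nabla\rho\cdot\big(Z_i\nabla z^\sharp_{n,i}-z^\sharp_{n,i}\nabla Z_i\big)\longrightarrow0 .\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:ae}]
We use the family of Section \ref{ss:family}. At regular parameters the minimizer $U_p$ is unique. By Proposition \ref{p:regular}(iii), it suffices to show that $U_p$ has no degenerate threshold point for almost every regular $p$. Suppose that this is false.

\emph{Step 1: reduction to a uniform class.} By Propositions \ref{p:order} and \ref{p:regular}(i), the translate of a solution to a degenerate point belongs to some class $\mathcal D(\kappa,L,\omega)$, with $\kappa$ rational and $L\in\N$. There are countably many charts, and countably many values of $\kappa$ and $L$. So we may fix all three and still have a non-negligible set of parameters.

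The hodograph transform $\psi_p$ of $U_p$ depends continuously on the regular parameter $p$. Hence the pairs $(p,y)$ such that $\psi_p(y+\cdot)\in\mathcal D(\kappa,L,\omega)$ for some $\omega$ form a Borel set. By measurable selection and the theorems of Lusin and Egorov, there are a compact set $K$ of regular parameters with positive measure, a continuous map $K\ni p\mapsto y_p\in B'_{1/2}$, and a single modulus $\omega$ such that
\[
\psi_p(y_p+\cdot)\in\mathcal D(\kappa,L,\omega)\qquad\text{for all }p\in K .
\]
Let $\gamma$ be as in \eqref{e:gamma}, and let $C_\ast,r_0$ be as in Proposition \ref{p:fast}.

\emph{Step 2: $N$ slowly decaying directions.} Fix $p\in K$ and translate so that $y_p=0$. Define $T$, $w$ and $m$ using $A=D^2F(\nabla(\psi_p)_1(0))$. For small $r$ consider the rescaled contact set $\mathcal C_r=\big((10r)^{-1}T^{-1}\mathcal C\big)\cap\overline{B_1'}$.

We claim that, for each $\theta\le r_0$ and all sufficiently small $r$, there is an $N$-dimensional space of $\mathcal C_r$-harmonic functions in $B_1^+$ whose elements satisfy
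\begin{equation}\label{e:slow}
\|\varphi\|_{\theta/10}\ge c(N)\,\theta^{\gamma-1/4}\|\varphi\|_1 .
\end{equation}
If $\kappa\ge3$, this is Lemma \ref{l:slow}. If $\kappa=2$, the capacity of $\mathcal C_r$ tends to zero by Proposition \ref{p:order}(ii). So there are functions $\rho_r$ that vanish near $\mathcal C_r$ and converge to $1$ in $H^1(B_1^+)$. For an affine function $P(y')$, the $\mathcal C_r$-harmonic function equal to $\rho_rP$ on $S$ then converges to $P$ in $H^1$. The affine functions of $y'$ form an $N$-dimensional space and satisfy $\|P\|_{\theta/10}\ge c\theta\|P\|_1$. This proves the claim.

Given such a function $\varphi$, let $d$ be the pair with $w(d)=\varphi(\cdot/10r)$ and $m(d)=0$. It belongs to $\mathcal V$ and solves the linearized problem in $B_{5r}$, with $A$ in place of $D^2F(\nabla(\psi_p)_i)$. Let $Z$ solve the true linearized problem in $B_{4r}$, with zero source and with $Z=d$ on $\partial B_{4r}$. The coefficients differ by $O(r^\alpha)$, so $\|Z-d\|_{4r}\le Cr^\alpha\|\varphi\|_1$. By \eqref{e:slow},
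\[
\|w(Z)\|_{\theta r}\ge\big(c\,\theta^{\gamma-1/4}-C\theta^{-N/2}r^\alpha\big)\|\varphi\|_1,\qquad\|Z\|_r\le C\|\varphi\|_1 .
\]
We fix first $\theta$ and then $r\le\theta$ so small that $\|w(Z)\|_{\theta r}>C_\ast\theta^\gamma\|Z\|_r$ whenever $\varphi\ne0$.

This inequality is stable under small perturbations in $L^2(B_r)$ of a basis of the space of these $Z$. By Proposition \ref{p:runge} there is therefore an $N$-dimensional subspace $\Pi\subset\mathcal Q$, spanned by rational vectors, such that
\begin{equation}\label{e:violate}
\|w(\dot U_q^\sharp)\|_{\theta r}>C_\ast\theta^\gamma\|\dot U_q^\sharp\|_r\qquad\text{for all }q\in\Pi\setminus\{0\}.
\end{equation}

\emph{Step 3: the degenerate point must move.} We claim that there is $n\in\N$ such that
\begin{equation}\label{e:move}
|q|\le n\,|y_{p+q}-y_p|\qquad\text{whenever }q\in\Pi,\quad|q|<1/n,\quad p+q\in K .
\end{equation}
If not, there are $q_k\in\Pi\setminus\{0\}$ with $q_k\to0$ and $p+q_k\in K$ such that $y_k\coloneqq y_{p+q_k}=o(|q_k|)$. We may assume that $q_k/|q_k|\to q$. The hodograph transforms are uniformly Lipschitz, so Proposition \ref{p:diff} gives
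\[
\frac{\psi_{p+q_k}(y_k+\cdot)-\psi_p}{|q_k|}\longrightarrow\dot U_q^\sharp\qquad\text{in }L^2(B_r).
\]
Both terms in the numerator belong to $\mathcal D(\kappa,L,\omega)$. The corresponding matrices in Proposition \ref{p:fast} converge to $A$. In the limit, that proposition gives $\|w(\dot U_q^\sharp)\|_{\theta r}\le C_\ast\theta^\gamma\|\dot U_q^\sharp\|_r$, which contradicts \eqref{e:violate}.

\emph{Step 4: conclusion.} Let $K_{\Pi,n}$ be the set of $p\in K$ for which \eqref{e:move} holds. It is a Borel set, since its complement in $K$ is a countable union of compact sets. By Steps 2 and 3, countably many sets $K_{\Pi,n}$ cover $K$.

Intersect $K_{\Pi,n}$ with a translate of $\Pi$, and consider a piece of this intersection of diameter less than $1/n$. On this piece, by \eqref{e:move}, $p$ is a Lipschitz function of $y_p\in\R^{N-1}$. Since $\dim\Pi=N$, the piece has zero Lebesgue measure in the translate of $\Pi$. As $\Pi$ involves only finitely many coordinates, Fubini's theorem shows that $K_{\Pi,n}$ is negligible. Then $K$ is negligible, a contradiction.
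\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Every neighborhood of $0$ in $\mathcal P$ has positive measure. By Theorem \ref{t:ae}, the data for which the conclusion holds are therefore dense in $\mathcal G$. It remains to show that the other data form a countable union of closed sets.

By the compactness of minimizers, the data having two minimizers at uniform distance at least $1/n$ form a closed set. Next, the open set of minimizers of each chart is a countable union of closed sets. Consider the data having a minimizer in one such closed set with a degenerate threshold point in $\overline{B'_{1/2}}$. They form a closed set, because the conditions $G(y)=\mu(y)=0$ and $a(y)=0$ pass to the limit by Proposition \ref{p:regular}(ii). For a datum outside all these sets, the minimizer is unique and has no degenerate threshold points. Then (A) and (B) follow from Proposition \ref{p:regular}(iii).
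\end{proof}

\begin{proof}[Proof of Corollary \ref{c:open}]
The data are positive, so the free boundaries stay away from $\partial D$, locally uniformly in $\mathcal G$. Suppose that the data $g_k$ converge in $\mathcal G$, that $U_k$ are corresponding minimizers, and that $x_k$ is a threshold point of $U_k$. Up to a subsequence, $U_k$ converges to a minimizer $U$, and $x_k$ converges to a two-phase point $x$ of $U$.

Since $N<N^\ast$, we have $x\in Reg(u,v)$. By Theorem \ref{t:flat}, $x$ is a threshold point. In particular, the threshold set of every minimizer is compact. If all the $x_k$ are degenerate, so is $x$, by Proposition \ref{p:regular}(ii). Hence the data for which no minimizer has a degenerate threshold point form an open set. This set is dense by Theorem \ref{t:main}.
\end{proof}

\end{document}
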